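\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\title{Transparent boundary conditions and the amoeba formula for non-Hermitian periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

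\begin{abstract}
We determine the limiting eigenvalue distribution of a non-Hermitian periodic lattice operator, restricted to a large domain of $\Z^d$, $d\ge2$, and perturbed by a random potential in a thin boundary layer. The limit does not depend on the shape of the domain. Its logarithmic potential is the minimum of the Ronkin function of the symbol, as conjectured by Wang, Song and Wang. The layer may have polylogarithmic thickness and the potential may be almost exponentially small. The proof replaces the periodic core by a transparent boundary condition, written as a fixed point equation for a Dirichlet-to-Dirichlet (DtD) operator. This operator is analyzed in Floquet-Bloch variables, and the disorder is handled by a diagonal scaling of the layer.
\end{abstract}

\section{Introduction and problem setting}

Lattices with gain, loss or non reciprocal couplings occur in photonics, acoustics, electrical circuits and open quantum systems (see the review \cite{AGU}). They are described by periodic operators which are not normal. In a finite sample, a positive fraction of the eigenmodes may then accumulate at the boundary, and the spectrum may stay far from the Floquet-Bloch spectrum however large the sample is. This is known as the non-Hermitian skin effect \cite{YW}. In mathematical terms, one asks for the limiting eigenvalue distribution of multilevel banded Toeplitz matrices.

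In dimension one, the answer goes back to Schmidt and Spitzer \cite{SS} and Hirschman \cite{Hi}; see Widom \cite{Wi} for matrix symbols, and the book \cite{BG}. In higher dimension, the closest rigorous results known to us are of three kinds.
\begin{itemize}
\item Multidimensional Szeg\H o theorems \cite{Li} give the growth of the determinant when the symbol has no zero and no winding. They concern energies outside the limiting spectrum.
\item For planar dimer models \cite{KOS}, the growth of determinants is governed by the Ronkin function even if the symbol vanishes. There, all terms of the determinant have the same sign.
\item For Toeplitz matrices perturbed by a small \emph{full} random matrix, the limit is the Floquet-Bloch distribution (see \cite{BPZ,SV} in dimension one). Such a noise couples distant sites and erases the skin effect.
\end{itemize}
For $d\ge2$, the spectrum of a perfect sample is observed to depend on its shape \cite{ZYF}. Wang, Song and Wang \cite{WSW} conjectured that a generic shape, or a local random perturbation such as a potential at the boundary, produces a universal distribution. They proposed an expression for it, the \emph{amoeba formula}, on the basis of a formal extension of Szeg\H o's theorem and of numerical experiments. We are not aware of an earlier proof. In this work, we prove the formula for random perturbations of the boundary.

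We call \emph{cell} a point of $\Z^d$, $d\ge2$, and \emph{site} a point of $\Z^d\times\{1,\dots,\nu\}$. The medium is described by the operator
\[
(Tu)(n)=\sum_{|m|\le r}a_m\,u(n+m),\qquad u:\Z^d\to\C^\nu,
\]
where $r\ge1$ and the $a_m$ are complex $\nu\times\nu$ matrices. Its symbol is $a(z)=\sum a_mz^m$. For $E\in\C$ and $\mu\in\R^d$, the Ronkin function and its infimum are
\begin{equation}\label{ronkin}
R_E(\mu)=\int_{\T^d}\log\big|\det\big(a(e^{\mu+ik})-E\big)\big|\,dk,\qquad
\Phi(E)=\inf_{\mu\in\R^d}R_E(\mu).
\end{equation}
Here $dk$ is the normalized measure on $\T^d=(\R/2\pi\Z)^d$. Given $\Omega\subset\R^d$, we set $\Omega_N=N\Omega\cap\Z^d$ and study the matrix
\[
H_N=\one_{\Omega_N}T\,\one_{\Omega_N}+V_N\qquad\hbox{on }\ell^2(\Omega_N;\C^\nu),
\]
under the following assumptions.
\begin{itemize}
\item {\bf (A1)} Any site can be reached from any other one by steps $x\to y$ such that $T(x,y)\ne0$.
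\item {\bf (A2)} If $\nu\ge2$, then $d\in\{2,3\}$, the matrix $a(z)$ has simple eigenvalues for at least one $z$, and the origin is interior to the Newton polytope of $\det(a(\cdot)-E)$ for at least one $E$. Nothing is required if $\nu=1$.
\item {\bf (A3)} $\Omega$ is the image of the open unit ball by a bi-Lipschitz homeomorphism $F$ of $\R^d$.
\item {\bf (A4)} $V_N$ is diagonal. It equals $\delta_N\xi_x$ at the sites $x$ of a set of cells $\cS_N\subset\Omega_N$ and vanishes elsewhere. Here $0<\delta_N\le1$, and the $\xi_x$ are independent copies of a bounded complex random variable $\xi$ with $\inf_{z\in\C}\E\log|\xi-z|>-\infty$. Moreover, one of the following holds.
\begin{itemize}
\item[(a)] $\cS_N$ contains the cells of $\Omega_N$ within distance $h_N$ of $\partial(N\Omega)$, and
\[
h_N/\log^2N\to\infty,\qquad |\cS_N|\log(2/\delta_N)=o(N^d).
\]
\item[(b)] $\cS_N=\Omega_N$, the law of $\xi$ is rotation invariant, $\delta_N\to0$, and $\log(1/\delta_N)\le N/\log^4N$.
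\end{itemize}
\end{itemize}

\begin{theorem}\label{main}
Assume {\bf (A1)-(A4)} and let $U_N(E)=|\Omega_N|^{-1}\log|\det(H_N-E)|$. Then, for every compact set $K\subset\C$,
\[
\E\,\|U_N-\Phi\|_{L^1(K)}\longrightarrow0 .
\]
Consequently, the eigenvalues $\lambda_j$ of $H_N$, counted with algebraic multiplicity, satisfy
\begin{equation}\label{amoeba}
\frac1{\nu|\Omega_N|}\sum_j\delta_{\lambda_j}\longrightarrow\frac1{2\pi\nu}\,\Delta\Phi\qquad\hbox{weakly, in probability.}
\end{equation}
\end{theorem}

Let us comment on the assumptions. Every bounded open convex set satisfies {\bf (A3)}. In {\bf (A4)}(a), one may take $\xi$ uniform on a real interval, a layer of thickness $\log^3N$, and any strength between $e^{-N/\log^4N}$ and $1$. The rest of the sample is then exactly periodic. Some perturbation is necessary, since \eqref{amoeba} fails for a perfect square (Proposition \ref{example}). We make no claim about layers of bounded thickness, nor about perfect samples of generic shape.

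\section{Formal presentation of the method}

The determinant is invariant under conjugation by $e^{\mu\cdot n}$, and this easily gives $\limsup U_N\le\Phi$. The difficulty is the lower bound, since the symbol vanishes and the terms of the determinant may cancel.

One ingredient, the elimination of the periodic region, follows Besse, Coatl\'even, Fliss, Lacroix-Violet and Ramdani \cite{BCFLR}, who build on \cite{FJ}. They reduce a locally perturbed periodic problem to the perturbed region. The periodic region is replaced by an exact non local condition, and the admissible traces are characterized by a fixed point equation for a DtD operator computed in Floquet-Bloch variables. Here the geometry is reversed: the perturbed region is the layer, and the periodic region is the bounded core. Our DtD operator resembles theirs, but is built from the whole space rather than from half-spaces. A generic weight $e^{\mu\cdot n}$ plays a role similar to their absorption.

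\subsubsection*{Step 1: Reduction to the layer}
The determinant is affine in each $\xi_x$. It is therefore essentially at least as large as the largest \emph{principal} minor $\cM$ of $T-E$ obtained by deleting sites of the layer. We show that $\cM$ also controls all the \emph{non principal} minors of this kind, once the layer is rescaled by a suitable weight $e^{\varphi}$. We then select an interface $\Sigma$ inside the layer along which $\varphi$ varies little.

\subsubsection*{Step 2: Characterization of the DtD operator}
The traces on $\Sigma$ of the solutions of the periodic problem inside $\Sigma$ are the solutions of $g=\cD g$, where $\cD$ is an explicit projector. Its diagonal is governed by $\nabla R_E(\mu)$, and it almost commutes with $\varphi$.

\subsubsection*{Step 3: Estimate of the determinant}
The sum of the squares of the non principal minors is a Gram determinant, in which no cancellation occurs. Its logarithm is convex in the weight, and Step 2 gives its derivative. We obtain
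\[
|\Omega_N|^{-1}\log\cM\ \gtrsim\ R_E(\mu)+\nabla R_E(\mu)\cdot(\bar\mu-\mu),
\]
where $\bar\mu$ is the mean slope of $\varphi$. The supremum of the right-hand side over $\mu$ is $R_E(\bar\mu)\ge\Phi(E)$.

\medskip
Section \ref{prelim} gathers the facts we need on the geometry and on $R_E$. The three steps are carried out in Sections \ref{layer}, \ref{dtd} and \ref{det}.

\section{Geometry of the layer and related results}\label{prelim}

\subsection{Notation and interfaces}

For a set of cells $\Lambda$, $|\Lambda|$ is its number of cells. When it indexes a matrix, $\Lambda$ stands for the set of its sites. We write $A_{X,Y}$ for the submatrix with rows $X$ and columns $Y$, $A_X=A_{X,X}$, and $\|A\|_1$ for the trace norm. If $\phi$ is a function of the site or of the cell, $\phi(X)$ denotes its sum over the \emph{sites} of $X$. The constants $C$ never depend on $N$, which is always assumed large.

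Let $L$ be a Lipschitz constant for $F$ and $F^{-1}$. We set
\[
F_N(x)=NF(x/N),\qquad g_N=|F_N^{-1}|,\qquad\Lambda_t=\{n\in\Z^d:\ g_N(n)<t\},
\]
so that $\Omega_N=\Lambda_N$ and $|\Omega_N|\asymp N^d$. Let $h=\min(h_N/L,\log^3N)$ in case (a), and $h=\log^3N$ in case (b). The \emph{core} and the \emph{layer} are
\[
\Omega^0=\Lambda_{N-h},\qquad S=\Omega_N\setminus\Omega^0\subset\cS_N .
\]
For $N/2\le t\le N$, we define an interface and a thickened interface by
\[
\Sigma_t=\{n:\ |g_N(n)-t|\le Lr\},\qquad\Sigma_t^*=\{n:\ |g_N(n)-t|\le w\},
\]
where $w$ is a large constant depending only on $d,L,r$. Note that
\begin{equation}\label{cross}
n\in\Lambda_t,\quad n'\notin\Lambda_t,\quad|n-n'|\le r\quad\Longrightarrow\quad n,n'\in\Sigma_t .
\end{equation}
For $\psi:\Sigma_t^*\to\R$, let $\Var_t\psi$ be the sum of $|\psi(n)-\psi(n')|$ over all $n,n'\in\Sigma_t^*$ with $|n-n'|_\infty\le1$.

Let $\ell_N$ be the least power of $2$ larger than $8LN$. For $s=1,2,4,\dots,2\ell_N$, let $\mathcal Q_s$ be the family of dyadic cubes of $\Z^d$ of side $s$ which meet $\Sigma_t$. We write $\widehat Q$ for the parent of $Q$, and $Q\sim Q'$ for cubes of the same side which are adjacent, possibly by a corner.

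\begin{lemma}\label{geom}
The following holds uniformly in $t\in[N/2,N]$.
\begin{itemize}
\item[(i)] A ball of radius $s\ge1$ contains at most $Cs^{d-1}$ cells of $\Sigma_t^*$. In particular $|\Sigma_t^*|\le CN^{d-1}$ and $|S|\le ChN^{d-1}$.
\item[(ii)] For every $\psi:\Sigma_t^*\to\R$, there are numbers $\psi_Q$, with $\psi_{\{n\}}=\psi(n)$, such that for all dyadic $s\le\ell_N$
\[
\sum_{Q\in\mathcal Q_s}\Big(|\psi_Q-\psi_{\widehat Q}|+\sum_{Q'\in\mathcal Q_s,\ Q'\sim Q}|\psi_Q-\psi_{Q'}|\Big)\le Cs^{2-d}\Var_t\psi .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathbb S$ be the sphere of radius $t$ centered at $0$. The unit cubes around the cells considered in (i) are mapped by $F_N^{-1}$ into the intersection of a ball of radius $Cs$ with a $C$-neighborhood of $\mathbb S$. Comparing volumes gives (i).

For (ii), extend $\psi$ by multilinear interpolation and let $f=\psi\circ F_N$ on $\mathbb S$. On a cap of radius $1$, the Lipschitz constant of $f$ is controlled by a bounded number of nearby terms of $\Var_t\psi$. Hence $\int_{\mathbb S}|\nabla f|\le C\Var_t\psi$.

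For $Q$ of side $s\ge2$, choose $y_Q\in\mathbb S$ with $\operatorname{dist}(F_N(y_Q),Q)\le C$. Let $\psi_Q$ be the mean of $f$ on the cap $\mathbb S\cap\B(y_Q,s)$, whose area is comparable to $s^{d-1}$. If $Q'=\widehat Q$ or $Q'\sim Q$, the Poincar\'e inequality on a cap containing both caps yields
\[
|\psi_Q-\psi_{Q'}|\le Cs^{2-d}\int_{\mathbb S\cap\B(y_Q,Cs)}|\nabla f| .
\]
These larger caps have bounded overlap, and (ii) follows for $s\ge2$. For $s=1$, each difference is directly controlled by nearby terms of $\Var_t\psi$.
\end{proof}

\subsection{Regular weights}

Given $E$ and $\mu$, we set
\[
P=T-E,\qquad P^\mu=e^{-\mu\cdot n}Pe^{\mu\cdot n},\qquad p(k)=a(e^{\mu+ik})-E=\sum_mp_me^{im\cdot k},
\]
so that $P^\mu(n,n')=p_{n'-n}$. We use two standard properties of the Ronkin function of a nonzero Laurent polynomial \cite{PR}. It is finite and convex on $\R^d$. It is also at least $\log|c|+v\cdot\mu$ whenever $v$ is a vertex of the Newton polytope and $c$ is the coefficient of $z^v$.

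\begin{definition}
The vector $\mu$ is \emph{regular} for $E$ if $0$ is a regular value of $\det p:\T^d\to\C\simeq\R^2$, and if $R_E$ is differentiable at $\mu$ with
\begin{equation}\label{grad}
\nabla R_E(\mu)=\re\sum_m m\int_{\T^d}\tr\big(p(k)^{-1}p_m\big)e^{im\cdot k}\,dk .
\end{equation}
\end{definition}

The first condition says that $\det p$ vanishes transversally on a submanifold of codimension $2$, possibly empty. Thus $p^{-1}$ is integrable.

\begin{lemma}\label{planes}
For almost every $E$, $\Phi(E)$ is finite and, for every $\varepsilon>0$, there are finitely many regular vectors $\mu_i$ such that
\[
\max_i\big\{R_E(\mu_i)+\nabla R_E(\mu_i)\cdot(\mu-\mu_i)\big\}\ge\Phi(E)-\varepsilon\qquad\hbox{for all }\mu\in\R^d .
\]
\end{lemma}

\begin{proof}
\emph{Almost every $\mu$ is regular.} Let $q(z,E)=\det(a(z)-E)$, $\operatorname{Log}z=(\log|z_j|)_j$ and
\[
\mathcal N_E=\{z\in(\C^*)^d:\ q=0,\ \nabla_zq=0\}.
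\]
If $\nu=1$, Sard's theorem shows that $\mathcal N_E$ is empty for a.e.\ $E$. If $\nu\ge2$, then $\pm q$ is monic in $E$ with nonzero discriminant, hence square free. The algebraic set $\{q=0,\ \nabla_{z,E}\,q=0\}$ thus has dimension at most $d-1$. For a.e.\ $E$, its slice has dimension at most $d-2$, and $E$ is a regular value of the last coordinate on the remaining part of $\{q=0\}$. Then $\mathcal N_E$ has real dimension at most $2d-4<d$.

In both cases $\operatorname{Log}\mathcal N_E$ is a null set. By Sard's theorem, a.e.\ $\mu$ is also a regular value of $\operatorname{Log}$ on the manifold $\{q(\cdot,E)=0\}\setminus\mathcal N_E$. For such $\mu$, the torus $\operatorname{Log}^{-1}(\mu)$ avoids $\mathcal N_E$ and is transversal to this manifold, which is the first condition. Finally, $\log|\det p|$ is plurisubharmonic in $\mu+ik$, hence belongs to $W^{1,1}_{\rm loc}$. Therefore \eqref{grad} holds in the sense of distributions, and so almost everywhere.

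\emph{Choice of the $\mu_i$.} The origin is interior to the Newton polytope of $q(\cdot,E)$ for all but finitely many $E$. This follows from {\bf (A1)} if $\nu=1$ and from {\bf (A2)} otherwise. Hence $R_E\to+\infty$ at infinity, and $\Phi(E)$ is finite. Take a closed ball $\B$ centered at $0$ with $R_E>R_E(0)+\varepsilon$ on $\partial\B$.

The function $R_E$ is the supremum of its tangent planes at regular points, because these points are dense. By compactness, the maximum $R'$ of finitely many such planes satisfies $R_E-\varepsilon\le R'\le R_E$ on $\B$. The convex function $R'$ is larger on $\partial\B$ than at $0$, so it increases along rays outside $\B$. Thus $R'\ge\Phi(E)-\varepsilon$ everywhere.
\end{proof}

\section{Reduction to the layer}\label{layer}

This section is deterministic. We fix $E$ and introduce
\[
\cM=\cM_N(E)=\max\big\{|\det P_X|:\ X\hbox{ a set of sites},\ \Omega^0\subset X\subset\Omega_N\big\}.
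\]

\subsection{Principal minors and diagonal scaling}

The next two results are in the spirit of the comparison between the structured singular value and its upper bound by diagonal scaling \cite{Do}, and of weight splitting for valuated matroids \cite{Mu}. We give direct proofs.

\begin{lemma}\label{scaling}
Let $G$ be a $J\times J$ matrix whose principal minors all have modulus at most $1$. Then there is $\phi\in\R^J$ such that
\[
|G(x,y)|\le K_J\,e^{\phi(x)-\phi(y)}\quad\hbox{for all }x,y,\qquad K_J=2(2J)^{1+\log J}.
\]
\end{lemma}

\begin{proof}
Consider a cycle of distinct indices $x_1,\dots,x_j$, with $x_{j+1}=x_1$, and its mean $\lambda=\prod_i|G(x_i,x_{i+1})|^{1/j}$. We claim that $\lambda\le K_J$, and may assume $\lambda>0$. Conjugation by a diagonal matrix changes neither principal minors nor means of cycles. We may thus assume that the $j$ entries of the cycle all have modulus $\lambda$. Let $G'$ be the principal submatrix on the cycle. There are two cases.
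\begin{itemize}
\item All other entries of $G'$ have modulus at most $\lambda/(2J)$. Then $G'$ is within distance $\lambda/2$ of $\lambda$ times a unitary matrix. Hence $1\ge|\det G'|\ge(\lambda/2)^j$, and $\lambda\le2$.
\item Another entry $G(x_i,x_{i'})$ has larger modulus. Together with the arc from $x_{i'}$ to $x_i$, which is empty if $i=i'$, it forms a cycle of length $j'<j$ and of mean at least $\lambda(2J)^{-1/j'}$.
\end{itemize}
In the second case, we repeat the argument with the new cycle. The lengths decrease strictly, so we reach the first case after losing a factor at most $(2J)^{\sum_{j'\le J}1/j'}$. This proves the claim.

The weights $\log(|G(x,y)|/K_J)\in[-\infty,\infty)$ therefore have no cycle of positive total weight. It suffices to let $\phi(x)$ be the largest total weight of a walk starting at $x$, the empty walk included.
\end{proof}

\begin{theorem}\label{gauge}
Assume $\cM>0$. There is a real function $\phi$ on the sites of $S$ such that
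\begin{equation}\label{gaugeineq}
\log|\det P_{X,Y}|+\phi(Y\cap S)-\phi(X\cap S)\le\log\cM+CN^{d-1}\log^5N
\end{equation}
for all sets of sites $X,Y\subset\Omega_N$ which contain $\Omega^0$ and have the same cardinality.
\end{theorem}

\begin{proof}
Let $J=\nu|S|\le CN^{d-1}\log^3N$. For $\zeta\in\C^J$, viewed as a diagonal matrix supported in $S$, set $\Theta(\zeta)=\det(P_{\Omega_N}+\zeta)$. This polynomial is affine in each variable, and its coefficients are the minors defining $\cM$. Let $\zeta^*$ maximize $|\Theta|$ on the closed unit polydisc, and let $A=P_{\Omega_N}+\zeta^*$. Then $0<|\det A|\le2^J\cM$.

Set $G=(A^{-1})_S$. For any set $Z$ of sites of $S$, we have $\det G_Z=\partial^Z\Theta(\zeta^*)/\Theta(\zeta^*)$, where $\partial^Z=\prod_{x\in Z}\partial_{\zeta_x}$. The polynomial $\partial^Z\Theta$ does not depend on the variables indexed by $Z$. Cauchy's inequality in these variables thus gives $|\det G_Z|\le1$.

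Let $\phi$ be given by Lemma \ref{scaling}. By Jacobi's formula for complementary minors,
\[
|\det A_{X,Y}|=|\det A|\,|\det G_{S\setminus Y,\,S\setminus X}|\le2^J\cM\,(JK_J)^J\,e^{\phi(X\cap S)-\phi(Y\cap S)} .
\]
Expanding $\det(A-\zeta^*)_{X,Y}$ with respect to $\zeta^*$, we get
\[
|\det P_{X,Y}|\le\sum_{Z\subset X\cap Y\cap S}|\det A_{X\setminus Z,\,Y\setminus Z}|\le\cM\,(4JK_J)^J\,e^{\phi(X\cap S)-\phi(Y\cap S)} .
\]
Since $\log(4JK_J)\le C\log^2N$, this is \eqref{gaugeineq}.
\end{proof}

\subsection{Choice of the interface}

Let $\mathcal Y_t$ be the family of the sets $Y$ of $\nu|\Lambda_t|$ sites such that $\Lambda_t\setminus\Sigma_t\subset Y\subset\Lambda_t\cup\Sigma_t$.

\begin{proposition}\label{quiet}
Assume that, for some constant $C_0$,
\begin{equation}\label{core}
|\det P_{\Omega^0}|\ge e^{-C_0N^d}.
\end{equation}
Then there are $t\in[N-2h/3,N-h/3]$ and $\varphi:\Sigma_t^*\to\R$ such that $\Var_t\varphi\le CN^d/h$ and, for all $Y\in\mathcal Y_t$,
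\begin{equation}\label{quietineq}
\log|\det P_{\Lambda_t,Y}|+\varphi(Y\cap\Sigma_t)-\varphi(\Lambda_t\cap\Sigma_t)\le\log\cM+CN^d/h .
\end{equation}
\end{proposition}

\begin{proof}
Let $\phi$ be given by Theorem \ref{gauge}. Call \emph{edge} a pair $(x,y)$ of distinct sites with $T(x,y)\neq0$. Consider the edges whose two ends lie in $S$, at distance more than $r$ from $\Omega^0$. They split into a bounded number of classes, in each of which distinct edges are at distance more than $r$ from each other.

In a given class, let $(x_j,y_j)$ be the edges with $\phi(y_j)>\phi(x_j)$. Take $X=\Omega^0\cup\{x_j\}_j$ and $Y=\Omega^0\cup\{y_j\}_j$. The matrix $P_{X,Y}$ is block diagonal, so
\[
|\det P_{X,Y}|=|\det P_{\Omega^0}|\prod_j|T(x_j,y_j)|\ge e^{-CN^d}.
\]
Since $\log\cM\le CN^d$, inequality \eqref{gaugeineq} gives $\sum_j(\phi(y_j)-\phi(x_j))\le CN^d$. Hence the sum of $(\phi(y)-\phi(x))_+$ over all the edges considered is at most $CN^d$.

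By {\bf (A1)} and periodicity, two sites in equal or adjacent cells are joined, in both directions, by chains of edges of bounded length. Consequently $\sum|\phi(x)-\phi(y)|\le CN^d$, where the sum runs over such pairs of sites in the region $N-3h/4\le g_N\le N-h/4$.

This region contains at least $h/C$ disjoint sets $\Sigma_t^*$ with $t$ in the required interval. One of them contributes at most $CN^d/h$ to the sum. On it, set $\varphi(n)=\phi(n,1)$. We apply \eqref{gaugeineq} with $X=\Lambda_t$, and replace $\phi$ by $\varphi$ at a cost $CN^d/h$.
\end{proof}

\section{Characterization of the DtD operator}\label{dtd}

Throughout this section, $E$ and a regular $\mu$ are fixed, and the constants may depend on them. They do not depend on $t\in[N/2,N]$. We write
\[
\Lambda=\Lambda_t,\qquad\Sigma=\Sigma_t,\qquad\Lambda^-=\Lambda\setminus\Sigma,\qquad\Lambda^+=\Lambda\cup\Sigma .
\]

\subsection{The transparent boundary condition}

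The periodic region acts on the layer through the space of traces
\[
\cL=\big\{u|_\Sigma:\ u\in\ell^2(\Lambda^+;\C^\nu),\ P^\mu u=0\hbox{ in }\Lambda\big\}.
\]
The Floquet-Bloch transform provides the bounded kernel
\[
\Gamma(n,n')=\gamma(n-n'),\qquad\gamma(n)=\int_{\T^d}p(k)^{-1}e^{ik\cdot n}\,dk,
\]
which satisfies $P^\mu\Gamma v=\Gamma P^\mu v=v$ for finitely supported $v$. By \eqref{cross}, the kernel of $W=[P^\mu,\one_\Lambda]$ is supported in $\Sigma\times\Sigma$. We define the DtD operator on $\ell^2(\Sigma;\C^\nu)$ by
\begin{equation}\label{defD}
\cD g=\big(\Gamma Wg+(1-\one_\Lambda)g\big)\big|_\Sigma .
\end{equation}
This is a discrete Calder\'on projector, as in the method of difference potentials \cite{Ry}.

\begin{theorem}\label{fixed}
The operator $\cD$ is a projector onto $\cL$. In particular, $g\in\cL$ if and only if $g=\cD g$.
\end{theorem}

\begin{proof}
For any $g$, the function $v=\Gamma Wg+(1-\one_\Lambda)g$ satisfies
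\[
\one_\Lambda P^\mu v=\one_\Lambda\big(P^\mu\one_\Lambda-P^\mu+P^\mu(1-\one_\Lambda)\big)g=0 .
\]
Thus $\cD g\in\cL$. Conversely, if $P^\mu u=0$ in $\Lambda$, then $P^\mu(\one_\Lambda u)=Wu$. Hence $\one_\Lambda u=\Gamma Wu$, which means that $\cD(u|_\Sigma)=u|_\Sigma$.
\end{proof}

We next compute the diagonal of $\cD$. For $\psi:\Sigma_t^*\to\R$ and $|m|\le r$, let
\[
b_m(\psi)=\sum_n\psi(n)\big(\one_{\Lambda+m}-\one_\Lambda\big)(n),\qquad b(\psi)=\big(b_{e_1}(\psi),\dots,b_{e_d}(\psi)\big),
\]
where $(e_j)$ is the canonical basis. For $\psi(n)=\mu\cdot n$, we have $b(\psi)=|\Lambda|\mu$.

\begin{proposition}\label{diag}
For every $\psi:\Sigma_t^*\to\R$, the trace being taken in $\ell^2(\Sigma;\C^\nu)$,
\[
\big|\re\tr\big(\psi(1-\one_\Lambda-\cD)\big)-\nabla R_E(\mu)\cdot b(\psi)\big|\le C\Var_t\psi .
\]
\end{proposition}

\begin{proof}
We have $(\Gamma W)(n,n)=\sum_m\gamma(m)p_m(\one_\Lambda-\one_{\Lambda+m})(n)$. Therefore
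\[
\tr\big(\psi(1-\one_\Lambda-\cD)\big)=\sum_mc_mb_m(\psi),\qquad c_m=\tr(\gamma(m)p_m),
\]
and $\re\sum_mc_mm=\nabla R_E(\mu)$ by \eqref{grad}. For $e=\pm e_j$,
\[
b_{m+e}-b_m-b_e=\sum_n\big(\psi(n+e)-\psi(n)\big)\big(\one_{\Lambda+m}-\one_\Lambda\big)(n)=O(\Var_t\psi).
\]
Since $b_0=0$, it follows that $b_m(\psi)=m\cdot b(\psi)+O(\Var_t\psi)$.
\end{proof}

\begin{remark}
This result has a simple meaning in a half-space $\{n_1>0\}$. After a partial Floquet-Bloch transform, the decaying modes are those carried by the propagation operator of \cite{BCFLR}. By the argument principle, their number differs from the number of Dirichlet conditions by the winding number of $\det p$ in $k_1$. The mean of this winding number over the other variables is $\partial_{\mu_1}R_E$.
\end{remark}

\subsection{Decomposition in Floquet-Bloch variables}

Fix $\beta\in C_c^\infty((-1,1)^d)$ equal to $1$ on $[-1/2,1/2]^d$, and let $\chi=\beta-\beta(2\,\cdot)$. Let $\Gamma_1$ be the convolution by $\gamma\beta$. For $\ell=2,4,\dots,\ell_N$, let $\Gamma_\ell$ be the convolution by $\gamma(n)\chi(n/\ell)$. Then $\Gamma=\sum_\ell\Gamma_\ell$ on $\Sigma\times\Sigma$, and $\Gamma_\ell(n,n')=0$ for $|n-n'|_\infty\ge\ell$.

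\begin{lemma}\label{block}
If $Q\in\mathcal Q_s$ and $s\le\ell$, then
\[
\|\one_{Q\cap\Sigma}\,\Gamma_\ell\,\one_\Sigma\|_1+\|\one_\Sigma\,\Gamma_\ell\,\one_{Q\cap\Sigma}\|_1\le Cs^{d-2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the symbol.} Let $\varrho=|\det p|$, which is Lipschitz. We have $\|\partial^\alpha p^{-1}\|\le C_\alpha\varrho^{-1-|\alpha|}$. By transversality, the part of $\{\varrho\le\tau\}$ in a ball of radius $\rho\le1$ has measure at most $C\tau^2\rho^{d-2}$. It follows that the mean of $\|p^{-1}\|$ on any ball of radius $1/\ell$ is at most $C\ell$, and that
\begin{equation}\label{tube}
\int_{\T^d}(1+s\varrho)^{-3}\,dk\le Cs^{-2}\qquad(s\ge1).
\end{equation}
We claim that the symbol $f_\ell$ of $\Gamma_\ell$ satisfies
\begin{equation}\label{symb}
\|f_\ell(k)\|\le C\ell\,(1+\ell\varrho(k))^{-4}.
\end{equation}
This is clear for $\ell=1$. For $\ell\ge2$, we have $f_\ell(k)=\int_{\R^d}\kappa(\eta)\,p(k-\eta/\ell)^{-1}d\eta$, where $\kappa$ is a multiple of $\widehat\chi$. It is a Schwartz function whose moments all vanish. The bound on the means gives $\|f_\ell\|\le C\ell$.

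If $\ell\varrho(k)\ge1$, we subtract from $p^{-1}$ its Taylor polynomial of degree $2$ at $k$, which does not change the integral. For $|\eta|\le c\ell\varrho(k)$, with $c$ small, the remainder is $O(|\eta|^3\ell^{-3}\varrho(k)^{-4})$. For larger $|\eta|$, the rapid decay of $\kappa$ shows that $p^{-1}$ and the polynomial each contribute $O(\ell(\ell\varrho(k))^{-4})$. This proves \eqref{symb}.

Now divide $\T^d$ into $s^d$ cubes $\theta$ of side $2\pi/s$. On each of them, $1+s\varrho$ varies by a bounded factor. By the Cauchy-Schwarz inequality, \eqref{tube}, \eqref{symb} and $s\le\ell$,
\begin{equation}\label{caps}
\sum_\theta\|f_\ell\|_{L^2(\theta)}\le C\Big(s^d\!\int(1+s\varrho)^{-3}\Big)^{1/2}\Big(\int(1+s\varrho)^3\|f_\ell\|^2\Big)^{1/2}\le Cs^{(d-2)/2}.
\end{equation}

\emph{Step 2: restriction to $\Sigma$.} Let $v\in\ell^2(\Z^d)$ have its Fourier transform supported in one cube $\theta$. Then $v=\omega*v$ for a kernel satisfying $|\omega(n)|\le Cs^{-d}(1+|n|/s)^{-d-1}$. Hence $|v|^2\le C|\omega|*|v|^2$. Lemma \ref{geom}(i) gives $\sum_{n\in\Sigma}|\omega(n-n')|\le C/s$ for all $n'$, so that
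\begin{equation}\label{restr}
\|v\|_{\ell^2(\Sigma)}\le Cs^{-1/2}\|v\|_{\ell^2(\Z^d)} .
\end{equation}

\emph{Step 3: expansion in operators of rank one.} Let $f$ be an entry of $f_\ell$, let $k_\theta$ be the center of $\theta$, and fix $n_Q\in Q$. Expanding $e^{i(k-k_\theta)\cdot(n-n_Q)}$ in a power series, we obtain
\[
\int_\theta f(k)e^{ik\cdot(n-n')}dk=\sum_{\alpha}\frac{i^{|\alpha|}}{\alpha!}\,u_\alpha(n)\,v_\alpha(n'),
\]
where
\[
u_\alpha(n)=e^{ik_\theta\cdot(n-n_Q)}\Big(\frac{n-n_Q}{s}\Big)^\alpha,\qquad
v_\alpha(n')=\int_\theta f(k)\big(s(k-k_\theta)\big)^\alpha e^{ik\cdot(n_Q-n')}dk .
\]
By Lemma \ref{geom}(i) and \eqref{restr},
\[
\|u_\alpha\|_{\ell^2(Q\cap\Sigma)}\le Cs^{(d-1)/2},\qquad\|v_\alpha\|_{\ell^2(\Sigma)}\le C\pi^{|\alpha|}s^{-1/2}\|f\|_{L^2(\theta)} .
\]
Summing over $\alpha$ and $\theta$ and using \eqref{caps}, we get the first bound. The second one follows by taking adjoints, since $f_\ell^*$ also satisfies \eqref{symb}.
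\end{proof}

\subsection{The commutator estimate}

\begin{theorem}\label{comm}
Let $\Pi$ be the orthogonal projector of $\ell^2(\Sigma;\C^\nu)$ onto $\cL$. For every $\psi:\Sigma_t^*\to\R$, we have $\|[\psi,\cD]\|_1\le C\log^2N\,\Var_t\psi$ and
\begin{equation}\label{density}
\big|\tr\big(\psi(1-\one_\Lambda-\Pi)\big)-\nabla R_E(\mu)\cdot b(\psi)\big|\le C\log^2N\,\Var_t\psi .
\end{equation}
\end{theorem}

\begin{proof}
In this proof, all kernels are restricted to $\Sigma\times\Sigma$. With the numbers of Lemma \ref{geom}(ii), we have on $\Sigma$, for each $\ell$,
\[
\psi=\sum_{Q\in\mathcal Q_\ell}\psi_Q\one_Q+\sum_{s<\ell}\ \sum_{Q\in\mathcal Q_s}(\psi_Q-\psi_{\widehat Q})\one_Q .
\]
The operator $\Gamma_\ell$ only couples equal or adjacent cubes of side $\ell$. Hence
\[
[\psi,\Gamma_\ell]=\sum_{Q\sim Q'\hbox{\scriptsize\ in }\mathcal Q_\ell}(\psi_Q-\psi_{Q'})\one_Q\Gamma_\ell\one_{Q'}
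+\sum_{s<\ell}\ \sum_{Q\in\mathcal Q_s}(\psi_Q-\psi_{\widehat Q})[\one_Q,\Gamma_\ell].
\]
By Lemmas \ref{geom} and \ref{block}, each pair of scales $s\le\ell$ contributes at most $C\Var_t\psi$ in trace norm. There are $O(\log^2N)$ such pairs, so $\|[\psi,\Gamma]\|_1\le C\log^2N\,\Var_t\psi$.

By \eqref{defD}, $[\psi,\cD]=[\psi,\Gamma]W+\Gamma[\psi,W]$, with $\|W\|\le C$. The moduli of the entries of $[\psi,W]$ add up to at most $C\Var_t\psi$. Each column of $\Gamma$ has norm at most $C\log N$, by Lemma \ref{block} with $s=1$. This proves the first assertion.

By Theorem \ref{fixed}, the projectors $\cD$ and $\Pi$ have the same range, so $\cD\Pi=\Pi$ and $\Pi\cD=\cD$. Consequently
\[
\big|\tr\big(\psi(\Pi-\cD)\big)\big|=\big|\tr\big(\psi(\cD\Pi-\Pi\cD)\big)\big|=\big|\tr\big([\psi,\cD]\,\Pi\big)\big|\le\|[\psi,\cD]\|_1 .
\]
Proposition \ref{diag} now gives \eqref{density}.
\end{proof}

\section{Characterization of the limiting distribution}\label{det}

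\subsection{The deterministic lower bound}

We keep the notation of Section \ref{dtd}.

\begin{proposition}\label{gram}
For every $\psi:\Sigma_t^*\to\R$,
\begin{multline*}
\max_{Y\in\mathcal Y_t}\Big\{\log|\det P^\mu_{\Lambda,Y}|+\psi(Y\cap\Sigma)-\psi(\Lambda\cap\Sigma)\Big\}\\
\ge|\Lambda|R_E(\mu)+\tr\big(\psi(1-\one_\Lambda-\Pi)\big)-CN^{d-1}\log N .
\end{multline*}
\end{proposition}

\begin{proof}
Let $B_0=P^\mu_{\Lambda,\Lambda^-}$ and $B_1=P^\mu_{\Lambda,\Sigma}$. By \eqref{cross}, $B_0^*B_0$ is the compression to $\Lambda^-$ of the operator $(P^\mu)^*P^\mu$, whose symbol is $p^*p$. Let $(v_j)$ be an orthonormal basis of eigenvectors of this compression. Jensen's inequality for the spectral measure of each $v_j$ gives
\begin{equation}\label{szego}
\log\det B_0^*B_0\ge\sum_j\big\langle v_j,\log\big((P^\mu)^*P^\mu\big)v_j\big\rangle=|\Lambda^-|\int_{\T^d}\tr\log(p^*p)\,dk=2|\Lambda^-|R_E(\mu).
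\end{equation}
In particular, $B_0$ is injective.

We now eliminate the unknowns in $\Lambda^-$. Let $\mathcal H$ be the orthogonal complement of the range of $B_0$ in $\ell^2(\Lambda;\C^\nu)$. Let $B:\ell^2(\Sigma;\C^\nu)\to\mathcal H$ be $B_1$ followed by the orthogonal projection onto $\mathcal H$. Then $\ker B=\cL$. In an orthonormal basis adapted to $\operatorname{Ran}B_0\oplus\mathcal H$, the matrix $P^\mu_{\Lambda,Y}$ is block triangular. The Cauchy-Binet formula therefore yields the factorization
\begin{equation}\label{factor}
\sum_{Y\in\mathcal Y_t}|\det P^\mu_{\Lambda,Y}|^2e^{2\psi(Y\cap\Sigma)}=\det(B_0^*B_0)\,\det(Be^{2\psi}B^*).
\end{equation}
For $f\in\mathcal H$, we have $P^\mu\Gamma f=f$, hence $B((\Gamma f)|_\Sigma)=f$. As $\gamma$ is bounded, $B$ has a right inverse of norm at most $CN^d$. Thus $\dim\mathcal H\le\nu|\Sigma|$ and
\begin{equation}\label{BB}
\log\det BB^*\ge-CN^{d-1}\log N .
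\end{equation}
The logarithm of the left-hand side of \eqref{factor} is a convex function of $\psi$. Its differential at $0$, computed on the right-hand side, is
\[
\psi\longmapsto2\tr\big(\psi B^*(BB^*)^{-1}B\big)=2\tr\big(\psi(1-\Pi)\big).
\]
By \eqref{szego} and \eqref{BB}, this logarithm is at least
\[
2|\Lambda^-|R_E(\mu)+2\tr\big(\psi(1-\Pi)\big)-CN^{d-1}\log N .
\]
It remains to note that $\mathcal Y_t$ has at most $2^{\nu|\Sigma|}$ elements, that $|\Lambda|-|\Lambda^-|\le|\Sigma|$, and that $\psi(\Lambda\cap\Sigma)=\tr(\psi\one_\Lambda)$.
\end{proof}

\begin{theorem}\label{lower}
Let $E$ be as in Lemma \ref{planes}. Along any sequence $N\to\infty$ for which \eqref{core} holds with a fixed $C_0$,
\[
\liminf\ |\Omega_N|^{-1}\log\cM_N(E)\ge\Phi(E).
\]
\end{theorem}

\begin{proof}
Fix $\varepsilon>0$ and the finite family $(\mu_i)$ of Lemma \ref{planes}. For each $N$, let $t$ and $\varphi$ be given by Proposition \ref{quiet}, and set $\bar\mu=b(\varphi)/|\Lambda|$. This vector does not depend on $i$.

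Take $\mu=\mu_i$ and $\psi(n)=\varphi(n)-\mu\cdot n$. Since $P^\mu=e^{-\mu\cdot n}Pe^{\mu\cdot n}$, the quantity maximized in Proposition \ref{gram} is exactly the left-hand side of \eqref{quietineq}. Moreover $b(\psi)=|\Lambda|(\bar\mu-\mu)$ and
\[
\log^2N\,\Var_t\psi\le C\log^2N\,\big(N^d/h+N^{d-1}\big)=o(N^d).
\]
Combining Proposition \ref{gram}, \eqref{density} and \eqref{quietineq}, we obtain for each $i$
\[
\log\cM\ge|\Lambda|\big\{R_E(\mu_i)+\nabla R_E(\mu_i)\cdot(\bar\mu-\mu_i)\big\}-o(N^d).
\]
Taking the maximum over $i$ gives $\log\cM\ge|\Lambda|(\Phi(E)-\varepsilon)-o(N^d)$. Finally, $|\Lambda|/|\Omega_N|\to1$ and $\varepsilon$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{Upper bound.} Fix $E$ and any $\mu$. The matrix $H_N-E$ is similar to $A=P^\mu_{\Omega_N}+V_N$, which is bounded uniformly in $N$ and in the disorder. By {\bf (A4)}, $\|V_N\|_1=o(N^d)$. Hence, for each integer $j\ge0$ and uniformly in the disorder,
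\[
\tr(A^*A)^j=|\Omega_N|\int_{\T^d}\tr(p^*p)^j\,dk+o(N^d).
\]
For $\eta>0$, we have $\log|\det A|\le\frac12\tr\log(A^*A+\eta)$. We approximate $\log(\cdot+\eta)$ by polynomials, let $N\to\infty$ and then $\eta\to0$, and minimize over $\mu$. This gives
\begin{equation}\label{upper}
\limsup_{N\to\infty}\ \operatorname*{ess\,sup}_{(\xi_x)}U_N(E)\le\Phi(E).
\end{equation}

\emph{Lower bound in the mean.} The assumptions on $\xi$ imply
\begin{equation}\label{onevar}
\E\log|c+c'\xi|\ge\log\max(|c|,|c'|)-C\qquad(c,c'\in\C).
\end{equation}
Indeed, use the boundedness of $\xi$ when $|c/c'|$ is large, and the bound on $\E\log|\xi-z|$ otherwise. We also have
\[
\det(H_N-E)=\sum_Z\det P_{\Omega_N\setminus Z}\prod_{x\in Z}(\delta_N\xi_x),
\]
where $Z$ runs over the sets of sites of $\cS_N$. Choose $Z\subset S$ with $|\det P_{\Omega_N\setminus Z}|=\cM$. We integrate the variables $\xi_x$ one at a time with \eqref{onevar}, keeping the linear coefficient if $x\in Z$ and the constant one otherwise. This gives
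\[
\E\log|\det(H_N-E)|\ge\log\cM-C|\cS_N|\log(2/\delta_N).
\]
In case (b), subharmonicity gives $\E\log|c+c'\xi|\ge\log|c|$. The variables outside $S$ then cost nothing, and $|\cS_N|$ can be replaced by $|S|\le CN^{d-1}\log^3N$. In both cases,
\begin{equation}\label{mean}
\E\,U_N(E)\ge|\Omega_N|^{-1}\log\cM_N(E)-o(1).
\end{equation}

\emph{Conclusion.} The functions $E\mapsto N^{-d}\log|\det(T-E)_{\Omega^0}|$ are logarithmic potentials of positive measures of bounded mass, supported in a fixed disc. They form a relatively compact family in $L^1_{\rm loc}(\C)$. Any subsequence thus has a further subsequence along which they converge a.e.\ to a finite limit. Along it, \eqref{core} holds for a.e.\ $E$ and all large $N$, with $C_0=C_0(E)$.

For such $E$, Theorem \ref{lower} and \eqref{mean} give $\liminf\E\,U_N(E)\ge\Phi(E)$. With \eqref{upper}, this implies $\E|U_N(E)-\Phi(E)|\to0$. The functions $U_N$ are potentials of the same type. They are therefore bounded in $L^2(K)$, uniformly in the disorder, and so uniformly integrable. Hence $\E\|U_N-\Phi\|_{L^1(K)}\to0$ along the subsequence, and consequently along the whole sequence.

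Finally, $\Delta U_N=2\pi|\Omega_N|^{-1}\sum_j\delta_{\lambda_j}$ and the $\lambda_j$ stay in a fixed disc. This gives \eqref{amoeba}. \qed

\subsection{The perturbation cannot be removed}

\begin{proposition}\label{example}
Let $f(z)=z+z^{-2}$, $a(z_1,z_2)=f(z_1)-f(z_2)$ and $\Omega=(0,1)^2$. Then {\bf (A1)-(A3)} hold. For $V_N=0$, the eigenvalue distribution converges to a measure different from $\Delta\Phi/2\pi$.
\end{proposition}

\begin{proof}
The assumptions are clear. By \cite{SS,Hi}, the eigenvalue distributions of the Toeplitz matrices with symbol $f$ converge to a measure $\sigma$ carried by the star $\{\lambda:\ \lambda^3\in[0,27/4]\}$. This star has logarithmic capacity $(27/16)^{1/3}$. On the square, the eigenvalues are the differences of two one-dimensional eigenvalues. Their distribution therefore converges, and the potential $U$ of the limit satisfies
\[
U(0)=\iint\log|\lambda-\lambda'|\,d\sigma(\lambda)\,d\sigma(\lambda')\le\frac13\log\frac{27}{16}.
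\]
On the other hand, $a=(z_1-z_2)\big(1-(z_1+z_2)z_1^{-2}z_2^{-2}\big)$. The function $R_0$ is convex and symmetric, so its infimum can be taken on the diagonal. By Jensen's formula,
\[
R_0(s,s)=s+\frac2\pi\int_0^{\pi/2}\log^+\big(2e^{-3s}\cos\alpha\big)\,d\alpha\ge\frac2\pi\int_0^{\pi/6}\log(2\cos\alpha)\,d\alpha\ge\frac13\log\sqrt3 .
\]
Since $\sqrt3>27/16$, we obtain $\Phi(0)>U(0)$.

If the two measures were equal, Theorem \ref{main} would give $\Phi=U$ almost everywhere. Now $R_E(\re\zeta)$ is plurisubharmonic in $(E,\zeta)$, so its infimum $\Phi$ over $\zeta$ is subharmonic by Kiselman's minimum principle \cite{Ki}. Subharmonic functions which agree almost everywhere agree everywhere, which is a contradiction.
\end{proof}

\section{Summary and conclusion}

We have proved the amoeba formula for samples whose boundary layer carries a random potential. The result covers all connected scalar models in every dimension $d\ge2$, and the multiband models satisfying {\bf (A1)-(A2)} in dimensions two and three. The lower bound on the determinant is obtained through the following steps.
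\begin{enumerate}
\item Average over the disorder, to reduce the problem to the largest principal minor $\cM$ (relation \eqref{mean}).
\item Rescale the layer, so that $\cM$ controls the non principal minors (Theorem \ref{gauge}).
\item Select an interface on which the scaling varies little (Proposition \ref{quiet}).
\item Eliminate the region inside the interface (relation \eqref{factor}).
\item Use the DtD operator to express the effect of the scaling through $\nabla R_E$ (Theorem \ref{comm}).
\end{enumerate}
The thickness $\log^2N$ comes only from the last step, where it counts pairs of dyadic scales. Layers of bounded thickness, and perfect samples with a smooth boundary, remain open.

\end{document}
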